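\documentclass[leqno,12pt]{amsart}
\usepackage{amssymb,amsmath,amsthm}
\usepackage{a4wide}
\usepackage{hyperref}

\theoremstyle{plain}
\newtheorem{lemma}{Lemma}[section]
\newtheorem{theorem}[lemma]{Theorem}
\newtheorem{proposition}[lemma]{Proposition}
\theoremstyle{remark}
\newtheorem{remark}[lemma]{Remark}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\fa}{\mathfrak a}
\newcommand{\conv}{\operatorname{conv}}
\newcommand{\Ind}{\operatorname{Ind}}

\title[Sharp bounds on unitary duals]{Sharp bounds on unitary duals of reductive groups -- non-archimedean case}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Let $G$ be a connected reductive group over a non-archimedean local field of any characteristic. We prove that the real part of the cuspidal support of an irreducible unitarizable representation of $G$ is dominated by that of the trivial representation. This answers a question of M.~Tadi\'c, who treated classical groups. The result follows from an optimal bound for each Bernstein component: the convex hull of the exponents at which unitarizability occurs is exactly the Minkowski sum of the corank one complementary series.

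In the second part $G$ is split and almost simple of rank at least two, in characteristic zero. We prove that, once the twists of the trivial and the Steinberg representation are removed, the optimal bound for the whole unitary dual is given by the subregular nilpotent orbit of the dual group.
\end{abstract}

\maketitle

\section{Introduction}

Let $G$ be the group of rational points of a connected reductive group over a non-archimedean local field $F$. Let $P=MN$ be a parabolic subgroup and $\sigma$ an irreducible unitarizable cuspidal representation of $M$. The positive unramified characters $\chi_\nu$ of $M$ are parameterized by a real vector space $\fa_M^*$. Write $\sigma_\nu=\chi_\nu\sigma$, let $I_P$ be normalized parabolic induction, and put
$$
U_\sigma=\{\nu\in\fa_M^*;\ I_P(\sigma_\nu)\text{ has an irreducible unitarizable subquotient}\}.
$$
M.~Tadi\'c proved that this set is compact (\cite{T83}, \cite{T88}). In \cite{T17} he asked how large it can be, both in a given Bernstein component and uniformly over all components. We answer the two questions for every $G$.

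Fix a minimal parabolic subgroup $P_0=M_0N_0$, with Weyl group $W$ and a $W$-invariant scalar product on $\fa_0^*=\fa_{M_0}^*$. We write $x\leq y$ if $y-x$ is a non-negative combination of simple roots. An irreducible representation $\pi$ of $G$ is a subquotient of some $I_P(\sigma_\nu)$ with $P$ standard and $\nu$ dominant. This $\nu$ depends only on $\pi$, and as in \cite{T17} we denote it by $\|\pi\|$. Define $\rho_P$ by $\chi_{\rho_P}=\delta_P^{1/2}$ and put $\rho=\rho_{P_0}$. Then $\|\mathbf 1_G\|=\rho$. The main result of \cite{T17} is the following.

\begin{theorem}[M.~Tadi\'c]\label{Tadic}
Let $\operatorname{char}(F)=0$, and let $\pi$ be an irreducible unitarizable representation of $Sp(2n,F)$ or of split $SO(2n+1,F)$. Then each coordinate of $\|\pi\|\in\R^n$ is at most the corresponding coordinate of $\rho$. The two vectors are equal only for the twists of the trivial and the Steinberg representation.
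\end{theorem}

Its proof relies on the work of J.~Arthur and C.~M\oe glin. The coordinatewise inequality is special to these groups. For split $SO(4n,F)$ the last coordinate of $\rho$ is $0$, while inducing the trivial representation of $GL(2,F)^n$ gives $(\frac12,\dots,\frac12)$. Tadi\'c asked whether the estimate holds more generally for the order $\leq$ (his $\leq_w$). It does.

\begin{theorem}\label{A}
Let $G$ and $F$ be arbitrary, and let $\pi$ be an irreducible subquotient of $I_P(\sigma_\nu)$, with $P$ standard and $\nu$ dominant.
\begin{enumerate}
\item[(i)] If $\pi$ is unitarizable, then $\|\pi\|\leq\rho_P\leq\|\mathbf 1_G\|$.
\item[(ii)] Let $G$ be almost simple and isotropic, and $\pi$ unitarizable. Then $\|\pi\|=\|\mathbf 1_G\|$ if and only if $\pi$ is $\eta$ or $\eta\otimes\mathrm{St}_G$, with $\eta$ finite dimensional.
\item[(iii)] The inequality $\|\pi\|\leq\|\mathbf 1_G\|$ holds as soon as $\pi$ has bounded matrix coefficients.
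\end{enumerate}
\end{theorem}

We deduce this from a bound for the individual sets $U_\sigma$. A reduced root $\alpha$ of the split center of $M$ determines a Levi subgroup $M_\alpha$ in which $M$ is maximal. Let $R_\sigma$ be the set of all non-zero vectors $\kappa\in\R\alpha$ such that $\sigma_\kappa$ induces reducibly to $M_\alpha$, where $\alpha$ runs over these roots. Each line $\R\alpha$ carries at most one pair $\pm\kappa$, and the segment $[-\kappa,\kappa]$ is then the closed complementary series of $M_\alpha$. For a finite symmetric set of vectors $R$, we form the Minkowski sum
$$
Z(R)=\sum_{\kappa\in R/\pm1}[-\kappa,\kappa].
$$

\begin{theorem}\label{B}
Let $G$, $F$ and $\sigma$ be arbitrary.
\begin{enumerate}
\item[(i)] Each $\nu\in U_\sigma$ is a non-negative combination of those $\kappa\in R_\sigma$ which satisfy $(\nu,\kappa)\leq(\kappa,\kappa)$.
\item[(ii)] The convex hull of $U_\sigma$ is equal to $Z(R_\sigma)$. At each vertex $\nu$ of this polytope, $I_P(\sigma_\nu)$ has a tempered subquotient.
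\end{enumerate}
\end{theorem}

Letting $\sigma$ run over its unitary unramified twists, one covers a whole Bernstein component. Part (i) is a non-convex refinement of (ii). Together with the estimate of the cuspidal reducibility points in \cite{T17}, it gives back the coordinatewise inequality (Remark \ref{classical}).

We now compare these results with earlier ones. For classical groups, bounds in terms of cuspidal reducibility points are in \cite{T09} and \cite{T17}. For modules over graded Hecke algebras, D.~Barbasch, D.~Ciubotaru and P.~Trapa bounded the Euclidean length of the central character \cite{BCT}. The closest general result is due to D.~Jiang, B.~Liu, C.-H.~Lo and L.~Mason-Brown \cite{JLLM}. They show that the infinitesimal character of the $L$-parameter of a unitarizable representation lies in the fundamental parallelepiped. They work with pure inner forms of quasi-split groups in characteristic zero, and assume a local Langlands correspondence satisfying the Kazhdan--Lusztig hypothesis. This is known for classical groups, principal series and unipotent representations, and in such cases their theorem also leads to $\|\pi\|\leq\rho$. They remark that Tadi\'c's bound is better where it applies, but that it does not seem to extend beyond classical groups. Theorem \ref{B} is such an extension. It uses neither Langlands parameters nor types.

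The principle behind the proof, that a complementary series cannot go to infinity, is the one used in \cite{T09}, \cite{T17} and \cite{JLLM}. We find the direction of the deformation by projecting to a convex set. Projections of this kind were used for real groups by S.~Salamanca-Riba and D.~Vogan \cite{SV}.

Our second topic is the gap between $\rho$ and the rest of the unitary dual. For non-trivial unramified unitarizable representations of $Sp(2n,F)$, $n\geq2$, Tadi\'c proved in \cite{T17} that $\|\pi\|\leq(n-1,\dots,1,0)$. We extend this to all unitarizable representations of all split groups. For $G$ split and almost simple, $\fa_0^*$ is a real form of a Cartan subalgebra of the dual Lie algebra. Let $2h\in\fa_0^*$ be the dominant neutral element of the subregular nilpotent orbit of that algebra. For $Sp(2n,F)$ we have $h=(n-1,\dots,1,0)$.

\begin{theorem}\label{C}
Let $\operatorname{char}(F)=0$, and let $G$ be split and almost simple, of rank at least two. If an irreducible unitarizable representation $\pi$ of $G$ is neither a character nor a twist of the Steinberg representation by a character, then
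$$
\|\pi\|\leq h .
$$
Equality holds for some tempered $\pi$.
\end{theorem}

For Iwahori-spherical representations with real infinitesimal character, the weaker inequality between the lengths of these two vectors is proved in \cite{BCT} (see also \cite{Ci}), and we use it. In types $A$ and $G_2$ the theorem can also be read off from the classifications \cite{T86} and \cite{Mu}. We do not obtain an analogue of Theorem \ref{C} for non-split groups or in positive characteristic.

Section 2 fixes notation. Theorems \ref{B} and \ref{A} are proved in Section 3. Section 4 prepares estimates for exponents in the split case, and Section 5 proves Theorem \ref{C}.

\section{Notation}

Representations are smooth and complex. We refer to \cite{Re} for the geometric lemma, second adjointness and the Langlands classification. All Levi subgroups $L$ contain $M_0$. We denote the split center of $L$ by $A_L$ and its Weyl group by $W_L$. We identify $\fa_L^*$ with the orthogonal complement in $\fa_0^*$ of the roots of $L$. For a parabolic subgroup $Q=LV$, the opposite one is $\bar Q$, and $r_Q$ is the normalized Jacquet functor. For an irreducible representation $\tau$ of $L$, the vector $e(\tau)\in\fa_L^*$ is defined by requiring that $\tau_{-e(\tau)}$ has unitary central character. The Hermitian contragredient of $\pi$ is $\pi^+$.

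Let $\Phi$ be the set of roots of $A_{M_0}$, with simple roots $\alpha_1,\alpha_2,\dots$. In sums over $\Phi$, roots are counted with multiplicity. For dominant $x,y$ we have $x\leq y$ if and only if $x\in\conv(Wy)$. The following lemma is well known.

\begin{lemma}\label{order}
{\rm(i)} Let $y=\sum y_j\alpha_j$. If for each $j$ we have $y_j\geq0$ or $(y,\alpha_j)\geq0$, then $y\geq0$.

{\rm(ii)} Let $L$ be standard, $x\in\fa_L^*$, and let $u$ be dominant. If $(x,H)\leq(u,H)$ for all dominant $H\in\fa_L^*$, then $x\leq u$.
\end{lemma}

\begin{proof}
Write $y=y^+-y^-$, where $y^\pm\geq0$ have disjoint supports. Then $(y,y^-)\geq0$ and $(y^+,y^-)\leq0$, so $y^-=0$. For (ii), apply (i) to $u-x$.
\end{proof}

Let $\pi$ be irreducible and let $\tau$ be an irreducible subquotient of $r_{\bar Q}(\pi)$. To $a\in A_L$ we attach $H\in\fa_L^*$ by $\chi_\lambda(a)=q_F^{(\lambda,H)}$, where $q_F$ is the cardinality of the residue field. These $H$ form a lattice. Suppose that $H$ lies in the open chamber of $Q$. Let $v\in\pi$ be a vector whose image in $r_{\bar Q}(\pi)$ is an eigenvector of $a$, with eigenvalue $\tau(a)$. By Casselman's pairing \cite[\S4]{Ca}, there is a vector $\tilde v$ of the contragredient such that
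\begin{equation}\label{asym}
|\langle\pi(a^k)v,\tilde v\rangle|=q_F^{k(e(\tau)-\rho_Q,H)}\qquad\text{for all large }k.
\end{equation}
Hence, if $\pi$ has bounded matrix coefficients,
\begin{equation}\label{bounded}
(e(\tau),H)\leq(\rho_Q,H)\qquad\text{for all $H$ in the closed chamber of $Q$ in $\fa_L^*$.}
\end{equation}

Let $M$ and $\sigma$ be as in the introduction, and put
$$
W(\sigma)=\{w\in W;\ wM=M,\ w\sigma\cong\sigma\}.
$$
This group preserves $R_\sigma$. Let $\Sigma(P)$ be the set of reduced roots of $A_M$ in $N$. For $\alpha\in\Sigma(P)$, let $\mu_\alpha$ be Harish-Chandra's $\mu$-function of $M_\alpha$. We need the following results of Harish-Chandra and Silberger (\cite[\S5.4]{Si1}, \cite{Si2}, \cite[IV, V]{Wa}; see \cite{H25} for a complete treatment). In them $\nu\in\fa_M^*$ is real.

\begin{enumerate}
\item[(R1)] If $R_\sigma\cap\R\alpha=\emptyset$, then $\mu_\alpha(\sigma_\nu)$ has neither zeros nor poles. We then put $\kappa_\alpha=0$.
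\item[(R2)] Otherwise $R_\sigma\cap\R\alpha=\{\pm\kappa_\alpha\}$ with $\kappa_\alpha\in\R_{>0}\alpha$, and some element of $W(\sigma)$ acts on $\fa_M^*$ as the reflection in $\alpha$. The function $\mu_\alpha(\sigma_\nu)$ vanishes on $(\nu,\alpha)=0$, has simple poles on $(\nu,\kappa_\alpha)=\pm(\kappa_\alpha,\kappa_\alpha)$, and has no other zeros or poles.
\item[(R3)] Away from the zeros and poles of $\mu_\alpha$, the standard intertwining operators of $M_\alpha$ at $\sigma_\nu$ are regular and bijective.
\item[(R4)] For $|t|\leq1$, all irreducible subquotients of the representation of $M_\alpha$ induced by $\sigma_{t\kappa_\alpha}$ are unitarizable.
\end{enumerate}

By (R2), $R_\sigma$ is a reduced root system in its span, in the sense of finite reflection groups (we do not require integrality).

\section{Bounding unitarizability for general groups}

We begin with an irreducibility criterion of a standard kind.

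\begin{lemma}\label{irr}
Let $\nu\in\fa_M^*$ and let $Q=LV$ be a parabolic subgroup with $L\supseteq M$. Assume that
\begin{enumerate}
\item[(a)] $(\nu,\kappa)\notin\{0,\pm(\kappa,\kappa)\}$ for each $\kappa\in R_\sigma$ which is not orthogonal to $\fa_L^*$;
\item[(b)] each $w\in W(\sigma)$ which fixes $\nu$ lies in $W_L$.
\end{enumerate}
Then $\tau\mapsto I_Q(\tau)$ is a bijection between the irreducible representations of $L$ and of $G$ with cuspidal support $(M,\sigma_\nu)$. Moreover, $I_Q(\tau)\cong I_{\bar Q}(\tau)$.
\end{lemma}

\begin{proof}
Embed $\tau$ in a representation $\Pi$ of $L$ parabolically induced by $\sigma_\nu$. The standard intertwining operator $I_Q(\Pi)\to I_{\bar Q}(\Pi)$ is a product of corank one operators, attached to the roots of $A_M$ in $V$. By (a) and (R1)--(R3) it is regular and bijective. Being the continuation of an integral over $\bar V$, it maps $I_Q(\tau)$ into $I_{\bar Q}(\tau)$. The same holds with $Q$ and $\bar Q$ exchanged. Both representations have finite length, so $I_Q(\tau)\cong I_{\bar Q}(\tau)$.

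By the geometric lemma, $r_Q(I_Q(\tau))$ has a filtration indexed by $W_L\backslash W/W_L$. The trivial double coset contributes $\tau$. The irreducible subquotients which come from another double coset have cuspidal supports $w(M,\sigma_\nu)$, with $w$ in that coset. By (b), these are not $L$-conjugate to $(M,\sigma_\nu)$. So $\tau$ is the only subquotient of $r_Q(I_Q(\tau))$ with cuspidal support $(M,\sigma_\nu)$, and it occurs once. In particular, $I_Q(\tau)$ determines $\tau$.

By Frobenius reciprocity, $\tau$ occurs in $r_Q$ of each non-zero subrepresentation of $I_Q(\tau)$. By second adjointness, it occurs in $r_Q$ of each non-zero quotient of $I_{\bar Q}(\tau)\cong I_Q(\tau)$. Multiplicity one now implies that $I_Q(\tau)$ is irreducible. Surjectivity follows from the exactness of $I_Q$.
\end{proof}

\begin{proposition}\label{deform}
Let $\nu\in U_\sigma$ and $\lambda\in\fa_M^*$, and put $\nu_t=\nu+t\lambda$. Let $J$ be an interval containing $0$. Assume that for each $t\in J$:
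\begin{enumerate}
\item[(a)] $(\nu_t,\kappa)\notin\{0,\pm(\kappa,\kappa)\}$ for each $\kappa\in R_\sigma$ with $(\lambda,\kappa)\neq0$;
\item[(b)] if $w\in W(\sigma)$, $\epsilon=\pm1$ and $w\nu_t=\epsilon\nu_t$, then $w\lambda=\epsilon\lambda$.
\end{enumerate}
Then $\nu_t\in U_\sigma$ for all $t\in J$.
\end{proposition}

\begin{proof}
Let $Q=LV$ be the parabolic subgroup whose roots are the $\gamma$ with $(\gamma,\lambda)\geq0$. Then $L\supseteq M$, $\lambda\in\fa_L^*$, and $W_L$ is the stabilizer of $\lambda$. So Lemma \ref{irr} applies to each $\nu_t$. A unitarizable subquotient of $I_P(\sigma_\nu)$ has the form $\pi=I_Q(\tau)$, and all $\pi_t=I_Q(\tau_{t\lambda})$, $t\in J$, are irreducible.

Since $\pi^+\cong\pi$, there is $w\in W(\sigma)$ with $w\nu=-\nu$. By (b), $w\lambda=-\lambda$, so $wL=L$ and $wQ=\bar Q$. The representation $\tau'=w(\tau^+)$ of $L$ has cuspidal support $(M,\sigma_\nu)$, and
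$$
I_Q(\tau)\cong I_Q(\tau^+)\cong I_{\bar Q}(\tau')\cong I_Q(\tau').
$$
Thus $\tau'\cong\tau$. It follows that
$$
\pi_t^+\cong I_Q\big((\tau^+)_{-t\lambda}\big)\cong I_{\bar Q}(\tau'_{t\lambda})\cong\pi_t.
$$
We have a continuous family of irreducible Hermitian representations over an interval, and $\pi_0$ is unitarizable. The signature on the vectors fixed by an open compact subgroup is constant in such a family, so all $\pi_t$ are unitarizable (\cite[\S3]{T93}).
\end{proof}

Let $R$ be a reduced root system. The vertices of $Z(R)$ are the vectors $z(R^+)=\sum_{\kappa\in R^+}\kappa$, where $R^+$ runs over the positive systems of $R$.

\begin{lemma}\label{zono}
{\rm(i)} For $\kappa\in R^+$ we have $(z(R^+),\kappa)\geq(\kappa,\kappa)$, with equality exactly when $\kappa$ is simple.

{\rm(ii)} Let $\nu\notin Z(R)$, let $\nu'$ be the point of $Z(R)$ nearest to $\nu$, and put $\lambda=\nu-\nu'$. Then $(\lambda,\nu)>0$, and $(\nu,\kappa)>(\kappa,\kappa)$ for each $\kappa\in R$ with $(\lambda,\kappa)>0$.
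\end{lemma}

\begin{proof}
(i) Put $z=z(R^+)$, and let $X$ be the set of positive roots which the reflection $s_\kappa$ makes negative. Then $z-s_\kappa z=2\sum_{\kappa'\in X}\kappa'$, so $(z,\kappa)=\sum_{\kappa'\in X}(\kappa',\kappa)$. All terms are positive, $\kappa\in X$, and $X=\{\kappa\}$ exactly when $\kappa$ is simple.

(ii) The function $(\lambda,\cdot)$ attains its maximum over $Z(R)$ at $\nu'$. As $0\in Z(R)$, we get $(\lambda,\nu)\geq(\lambda,\lambda)>0$. Further, $\nu'$ is a convex combination of vertices $z(R^+)$ at which this maximum is attained. If $(\lambda,\kappa)>0$, then all these $R^+$ contain $\kappa$. So (i) gives $(\nu,\kappa)>(\nu',\kappa)\geq(\kappa,\kappa)$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{B}]
(i) For $x\in\fa_M^*$ put
$$
R(x)=\{\kappa\in R_\sigma;\ (x,\kappa)\leq(\kappa,\kappa)\}.
$$
Let $C$ be the closed convex cone generated by $R(\nu)$ (it is $\{0\}$ if $R_\sigma$ is empty). Let $\nu'$ be the point of $C$ nearest to $\nu$, and suppose that $\lambda=\nu-\nu'$ is not zero. Then $(\lambda,\kappa)\leq0$ for all $\kappa\in R(\nu)$. Moreover, $\nu'$ is the point of $C$ nearest to $\nu_t=\nu+t\lambda$, for each $t\geq0$.

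We claim that $R(\nu_t)=R(\nu)$ for $t\geq0$. If $\kappa\in R(\nu)$, then $(\nu_t,\kappa)\leq(\nu,\kappa)$, so $\kappa\in R(\nu_t)$. If $\kappa\notin R(\nu)$, then $-\kappa\in R(\nu)$. Hence $(\lambda,\kappa)\geq0$ and $\kappa\notin R(\nu_t)$.

We now check the assumptions of Proposition \ref{deform} for $J=[0,\infty)$. If $(\lambda,\kappa)>0$, then $\kappa\notin R(\nu_t)$, that is, $(\nu_t,\kappa)>(\kappa,\kappa)$. This gives (a). If $w\in W(\sigma)$ and $w\nu_t=\epsilon\nu_t$, then the isometry $\epsilon w$ preserves $R_\sigma$ and fixes $\nu_t$. So it preserves $R(\nu_t)$ and $C$. Therefore it fixes $\nu'$ and $\nu_t-\nu'=(1+t)\lambda$. This gives (b).

Thus $U_\sigma$ contains a ray, which contradicts its compactness. Hence $\nu\in C$.

(ii) Suppose that $\nu\in U_\sigma$ is not in $Z(R_\sigma)$. The vector $\lambda$ of Lemma \ref{zono}(ii) satisfies $(\lambda,\nu)>0$, and $(\lambda,\kappa)\leq0$ for all $\kappa\in R(\nu)$. This contradicts (i). So $U_\sigma\subseteq Z(R_\sigma)$.

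Let now $\nu$ be a vertex of $Z(R_\sigma)$. The orthogonal complement of $R_\sigma$ in $\fa_M^*$ is an intersection of root hyperplanes, so it equals $\fa_L^*$ for a Levi subgroup $L\supseteq M$. The $\mu$-function of $L$ is the product of the $\mu_\alpha$ with $M_\alpha\subseteq L$. By (R1), (R2) and Lemma \ref{zono}(i), none of the factors vanishes at $\sigma_\nu$, and exactly $\dim\fa_M^*-\dim\fa_L^*$ of them have a pole there. Also $\nu\perp\fa_L^*$. By Heiermann's theorem \cite[8.7]{H04}, a cuspidal representation which is unitary on $A_L$, and at which the $\mu$-function of $L$ has a pole of this order, lies in the cuspidal support of a square integrable representation of $L$. Inducing that representation to $G$, we get tempered subquotients of $I_P(\sigma_\nu)$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{A}]
(i) For $\alpha\in\Sigma(P)$ put $\rho_\alpha=\rho_{P\cap M_\alpha}\in\R_{>0}\alpha$, so that $\rho_P=\sum_\alpha\rho_\alpha$. An irreducible subrepresentation of $I_{\bar P\cap M_\alpha}(\sigma_{\kappa_\alpha})$ is unitarizable by (R4). Applying \eqref{bounded} to it, we get $\kappa_\alpha\in[0,\rho_\alpha]$. Theorem \ref{B} gives
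\begin{equation}\label{sum}
\nu=\sum_{\alpha\in\Sigma(P)}t_\alpha\kappa_\alpha,\qquad|t_\alpha|\leq1 .
\end{equation}
Each $\rho_\alpha$ is half of a sum of positive roots. Hence $\nu\leq\rho_P\leq\rho$.

(ii) Let $G^+$ be the subgroup of $G$ generated by the unipotent radicals of the parabolic subgroups. It is normal, $G=M_0G^+$, and $G^+$ is generated by the analogous subgroups $M_\alpha^+$ for $M=M_0$ and $\alpha$ simple. A finite dimensional $\eta$ is trivial on $G^+$, and $G/G^+$ is compact. So $\|\eta\|=\|\eta\otimes\mathrm{St}_G\|=\rho$.

Conversely, let $\nu=\rho$. By \eqref{sum}, $P=P_0$ and $\kappa_\alpha=\rho_\alpha$ for all $\alpha$. Write $\Ind$ for unnormalized induction. By the Langlands classification, $I_{\bar P_0}(\sigma_\rho)=\Ind_{\bar P_0}^G(\sigma)$ has a unique irreducible subrepresentation $\eta$.

For a simple root $\alpha$, let $\eta_\alpha$ be the irreducible subrepresentation of $\Ind_{\bar P_0\cap M_\alpha}^{M_\alpha}(\sigma)$. It is unitarizable by (R4). By \eqref{asym}, its matrix coefficients do not all vanish at infinity on $M_\alpha^+$. The Howe--Moore theorem \cite{HM} implies that $\eta_\alpha$ is trivial on $M_\alpha^+$. Now $\Ind_{M_\alpha\bar P_0}^G(\eta_\alpha)$ is a subrepresentation of $\Ind_{\bar P_0}^G(\sigma)$, so it contains $\eta$. Hence the functions in $\eta$ are left invariant under each $M_\alpha^+$, and therefore under $G^+$. Thus $\eta$ is trivial on $G^+$, and evaluation at $1$ gives $\eta|_{M_0}\cong\sigma$. In particular, $\eta$ is finite dimensional and unitarizable.

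For some minimal parabolic subgroup $P'$ we have $\pi\hookrightarrow I_{P'}(\sigma_\rho)=\eta\otimes I_{P'}(\chi_\rho)$. So the unitarizable representation $\tilde\eta\otimes\pi$ has an irreducible quotient $\pi'$ which occurs in $I_{P'}(\chi_\rho)$, and $\pi\hookrightarrow\eta\otimes\pi'$. By Casselman's theorem (\cite{Ca81}, \cite[XI.4]{BW}), the only unitarizable subquotients of $I_{P'}(\chi_\rho)$ are $\mathbf 1_G$ and $\mathrm{St}_G$. In both cases $\eta\otimes\pi'$ is irreducible, since it is a subquotient of a principal series and its minimal Jacquet module is irreducible.

(iii) By the Langlands classification, $\pi\hookrightarrow I_{\bar Q}(\tau_\lambda)$, with $Q=LV$ standard, $\tau$ tempered and $\lambda\in\fa_L^*$ dominant. By \eqref{bounded} and Lemma \ref{order}(ii), $\lambda\in\conv(W\rho)$. The support function of this polytope is $N_G(H)=\frac12\sum_{\gamma>0}|(\gamma,H)|$.

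For $H\in\fa_0^*$, let $H_L\in\fa_L^*$ be the average of $H$ over $W_L$. The function $N_G-N_L$ is convex and $W_L$-invariant, and $N_L(H_L)=0$. Therefore
$$
(\lambda,H)=(\lambda,H_L)\leq(N_G-N_L)(H_L)\leq(N_G-N_L)(H).
$$
Part (i) for $L$ gives $(\|\tau\|,H)\leq N_L(H)$. So $\|\tau\|+\lambda\in\conv(W\rho)$, and this vector is $W$-conjugate to $\|\pi\|$.
\end{proof}

\begin{remark}\label{classical}
Let $G$ and $\pi$ be as in Theorem \ref{Tadic}, and let $q$ be the rank of the classical factor of $M$. Suppose that $\nu_i>\rho_i$ for some coordinate, and take the largest such $i$. Then $i\leq n-q$. For $k\leq i$ we have $\nu_k-\nu_l>1$ if $l>i$, and $\nu_k+\nu_l>1$ if $l\neq k$. We also have $\nu_k>\rho_{n-q}$, and $\rho_{n-q}$ bounds the cuspidal reducibility points by \cite[\S3]{T17}. Hence $e_1+\dots+e_i$ is non-positive on $R(\nu)$ and positive on $\nu$. This contradicts Theorem \ref{B}(i), and so we recover the inequality of Theorem \ref{Tadic}.
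\end{remark}

\section{Exponents of unitarizable representations of split groups}

From now on $\operatorname{char}(F)=0$ and $G$ is split. We write $T=M_0$. Let $X_\gamma$ be the root subgroup of $\gamma\in\Phi$, and let $\omega_j$ be the fundamental weights. We use the numbering and the coordinates of Bourbaki. In a simply laced system all roots count as long. For $\theta\in\Phi$ put
$$
D_\theta=\sum_{\gamma>0}\cos^2(\gamma,\theta)\,\gamma .
$$
Let $\theta=\alpha_i$, and let $H=(H_1,\dots,H_n)$ be dominant and orthogonal to $\theta$. A direct computation gives
\begin{equation}\label{AC}
(D_\theta,H)=\tfrac12\sum_k|H_k-H_i|\ \text{ in type }A_{n-1},\qquad
(D_\theta,H)=\sum_k\max(H_k,H_i)\ \text{ in type }C_n.
\end{equation}

The next lemma sharpens \eqref{bounded}. Its method, restriction to a Heisenberg group, comes from the work on the decay of matrix coefficients by R.~Howe \cite{Ho}, J.-S.~Li \cite{Li}, and Li and C.-B.~Zhu \cite{LZ}. We need the bound in the form of a sum over roots, because we shall add it over the groups $M_\alpha$.

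\begin{lemma}\label{decay}
Let $G$ be split reductive, $\pi$ irreducible unitarizable, $Q=LV$ standard, and $\tau$ an irreducible subquotient of $r_{\bar Q}(\pi)$. Let $\theta$ be a root of $L$ such that $X_\theta$ acts non-trivially in $\tau$. Let $\Phi_\theta$ be the irreducible component of $\Phi$ containing $\theta$. Assume one of the following:
\begin{enumerate}
\item[(a)] $\theta$ is long in $\Phi_\theta$, and $\Phi_\theta$ is not of type $G_2$;
\item[(b)] $\Phi_\theta$ is of type $C_p$, $p\geq2$, and $L$ meets it in the Siegel Levi subgroup.
\end{enumerate}
Then $(e(\tau),H)\leq(\rho-D_\theta,H)$ for all dominant $H\in\fa_L^*$.
\end{lemma}

\begin{proof}
We may assume that $H$ lies in the open chamber and is attached to $a\in A_L$, and we may replace $a$ by a power. Choose $z\in X_\theta$ which has an eigenvalue $\zeta\neq1$ in $\tau$. The element $z$ lies in a compact subgroup and commutes with $a$. So in \eqref{asym} we can choose $v$ with $\pi(z)v=\zeta v$. It is enough to show that for each smooth vector $v'$ and each $\varepsilon>0$
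\begin{equation}\label{goal}
\langle\pi(a^k)v,v'\rangle=O\big(q_F^{-k(D_\theta,H)+k\varepsilon}\big).
\end{equation}

(b) Write $a=a_1a_2$, where $a_1$ comes from the factor $Sp(2p,F)$ and $a_2$ centralizes it. The restriction of $\pi$ to $Sp(2p,F)$ has no invariant vectors. For such a representation, \cite[Theorem 1.1]{Oh} bounds the matrix coefficients at $a_1^k$ by $O(q_F^{-k(H_1+\dots+H_p)+k\varepsilon})$. The bound is uniform over the unit vectors fixed by a given open compact subgroup. Apply it to $\pi(a_2^k)v$ and $v'$. Since $H_1=\dots=H_p$, we get \eqref{goal} from \eqref{AC}.

(a) The $X_\gamma$ with $\langle\gamma,\theta^\vee\rangle>0$ generate a Heisenberg group $\mathcal H$ with center $X_\theta$. Let $\delta_1,\dots,\delta_m$ be the positive long roots orthogonal to $\theta$ for which $(\theta\pm\delta_i)/2$ are roots. They are mutually orthogonal. Their number $m$ is $1$, $n-1$, $3$ in types $B_n$, $C_n$, $F_4$, and it is $0$ otherwise.

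Let $S$ be the product of the groups $SL(2,F)$ attached to the $\delta_i$. Write $a=a_1a_2$, where $a_1$ comes from $S$ and $a_2$ centralizes it. Both $S$ and $a_2$ centralize $X_\theta$, so they act symplectically on $\mathcal H/X_\theta$. Under the $i$-th factor of $S$, this space is a sum of trivial and standard representations. The standard ones are indexed by the roots $\gamma$ with $\langle\gamma,\theta^\vee\rangle=\langle\gamma,\delta_i^\vee\rangle=1$. Their number is odd, since the involution $\gamma\mapsto\theta+\delta_i-\gamma$ has exactly one fixed point. Therefore the metaplectic cover is non-trivial over each factor of $S$.

We may assume that $\pi(z)v'=\zeta v'$. By the Stone--von Neumann theorem, the $\zeta$-eigenspace of $z$ in the completion of $\pi$ is a direct integral
$$
\int^\oplus\Omega_\psi\otimes\pi_\psi
$$
over the characters $\psi$ of $X_\theta$ with $\psi(z)=\zeta$. Here $\Omega_\psi$ is the Heisenberg--Weil representation, and $\pi_\psi$ is a unitary representation of the cover of $S\times\langle a_2\rangle$ which is genuine for each factor of $S$. As $v$ and $v'$ are smooth, they are supported on a compact set of non-trivial characters $\psi$. Their components lie in $\Omega_\psi^{\Lambda}\otimes\pi_\psi^{K}$, where $\Lambda\subset\mathcal H$ and $K$ in the cover of $S$ are open compact subgroups independent of $\psi$. The dimension of $\Omega_\psi^\Lambda$ is bounded. So it is enough to estimate the matrix coefficients of unit vectors in the two factors, uniformly in $\psi$.

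Take a Schr\"odinger model given by an $a$-stable polarization. There $\Omega_\psi^\Lambda$ consists of functions supported in a fixed lattice and invariant under another one, and $a$ acts by a normalized dilation. Hence the coefficients at $a^k$ are $O(q_F^{-kc_1})$, where
$$
c_1=\tfrac12\sum_{\gamma>0,\ \langle\gamma,\theta^\vee\rangle=1}(\gamma,H)=\tfrac14\sum_{\gamma>0,\ (\gamma,\theta)\neq0}(\gamma,H).
$$

An irreducible genuine unitary representation of the double cover of $SL(2,F)$ is tempered or has exponent at most $\frac12$, the exponent of the trivial representation being $1$ (see \cite{Ge}). So its coefficients are in $L^{4+\varepsilon}$. By \cite{CHH}, the representation $\pi_\psi\otimes\bar\pi_\psi$ of $S$ is tempered, and the coefficients of its $K$-fixed unit vectors are bounded by a fixed multiple of Harish-Chandra's function $\Xi_S$. Thus the coefficients of unit vectors of $\pi_\psi^K$ at $a^k$ are $O(q_F^{-kc_2+k\varepsilon})$, where $c_2=\frac14\sum_i(\delta_i,H)$.

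The short roots not orthogonal to $\theta$ are the $\pm(\delta_i\pm\theta)/2$. So $c_2$ is $\frac14\sum(\gamma,H)$, summed over the positive ones among them. For these roots $\cos^2(\gamma,\theta)=\frac12$, while for the long roots $\gamma\neq\pm\theta$ not orthogonal to $\theta$ it is $\frac14$. Hence $c_1+c_2=(D_\theta,H)$, which proves \eqref{goal}.
\end{proof}

In the rest of the paper $G$ is almost simple, of rank at least two. Put $\xi=\rho-h$. The weighted Dynkin diagrams of the subregular orbits give the following description of $\xi$.
\begin{itemize}
\item In type $A_{n-1}$, $\xi=\frac12(\omega_m+\omega_{n-m})$, where $m=\lfloor n/2\rfloor$.
\item In the other types, $\xi=\omega_b$. Here $\alpha_b$ is the branch node in types $D$ and $E$, and the long root at the multiple bond in types $B$, $C$, $F$ and $G$.
\end{itemize}

\begin{lemma}\label{comb}
Let $\Phi$ be not of type $G_2$. If $\theta$ is a simple root and $H$ is dominant and orthogonal to $\theta$, then $(\rho-D_\theta,H)\leq(h,H)$.
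\end{lemma}

\begin{proof}
We have to show that $(D_\theta,H)\geq(\xi,H)$. In types $A$ and $C$ this follows from \eqref{AC}, because $(\xi,H)$ is $\frac12\sum_{k\leq m}(H_k-H_{n+1-k})$ and $\sum_kH_k$, respectively.

In the remaining types ($B_n$ with $n\geq3$, $D$, $E$ and $F_4$), write $D_i=D_{\alpha_i}$. Let $b=i_0,i_1,\dots,i_k=i$ be the path from $b$ to $i$ in the Dynkin diagram. The lemma follows from the formula
\begin{equation}\label{Di}
D_i=\omega_b+\sum_{l=1}^{k-1}l\,\alpha_{i_l}+\frac{k+1}2\,\alpha_i ,
\end{equation}
which we prove by induction on $k$. A simple reflection permutes the other positive roots. Hence $\langle D_i,\alpha_i^\vee\rangle=2$, and $D_i$ is orthogonal to each simple root orthogonal to $\alpha_i$. The right hand side of \eqref{Di} has the same two properties.

Let $k=0$. The root $\alpha_b$ and its neighbors span a subsystem $\Phi'$ of type $D_4$ or $B_3$, and we only have to compare scalar products with its simple roots. The Weyl group of $\Phi'$ contains $-1$ and permutes the positive roots outside $\Phi'$, so these roots contribute nothing. Inside $\Phi'$ we have $\alpha_b=e_2-e_3$ and $\omega_b=e_1+e_2$, and the sum is $\alpha_b+e_1+\frac12(e_2+e_3)=\omega_b+\frac12\alpha_b$.

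Let $k\geq1$ and $i'=i_{k-1}$. For $u$ orthogonal to $\alpha_i$ and $\alpha_{i'}$, the quadratic form
$$
x\mapsto\sum_{\gamma>0}(\gamma,u)\frac{(\gamma,x)^2}{(\gamma,\gamma)}
$$
is invariant under both reflections. So it is proportional to $(x,x)$ on the plane spanned by $\alpha_i$ and $\alpha_{i'}$. This gives $(D_i,u)=(D_{i'},u)$, that is, $D_i-D_{i'}$ lies in this plane. By induction, so does the difference of the two sides of \eqref{Di}. This difference is orthogonal to $\alpha_i$ and to a second neighbor of $\alpha_{i'}$. Hence it is zero.
\end{proof}

\section{Bounding the rest of the unitary dual of a split group}

Put $Z'=\conv(Wh)$. We first treat the representations outside the principal series.

\begin{proposition}\label{nonprincipal}
If $M\neq T$, then $U_\sigma\subseteq Z'$.
\end{proposition}

\begin{proof}
In type $G_2$, $Z'$ is the hexagon spanned by the short roots, and $\fa_M^*$ is spanned by a root $\gamma$. By \cite[\S8]{Sh} (see also \cite{Mu}), a non-zero reducibility point is $\pm\gamma/2$ if $\gamma$ is long, and is $\pm\gamma/2$ or $\pm\gamma$ if $\gamma$ is short. All these points lie in $Z'$, so Theorem \ref{B} applies.

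In the other types, let $\nu\in U_\sigma$. We may assume that $P$ is standard and $\nu$ is dominant. Choose a simple root $\theta$ of $M$, long if possible. Since $\sigma$ is cuspidal, $X_\theta$ acts non-trivially in it.

Let $\alpha\in\Sigma(P)$. If $\theta$ is not long in its component of the root system of $M_\alpha$, then all roots of $M$ are short. That component then has exactly one long simple root, so we are in case (b) of Lemma \ref{decay}. Otherwise we are in case (a). Apply the lemma to an irreducible subrepresentation of $I_{\bar P\cap M_\alpha}(\sigma_{\kappa_\alpha})$, which is unitarizable by (R4). For dominant $H\in\fa_M^*$ we obtain
$$
(\kappa_\alpha,H)\leq\sum_{\gamma>0\text{ in }M_\alpha}\big(\tfrac12-\cos^2(\gamma,\theta)\big)(\gamma,H).
$$
The roots of $M$ contribute zero, and each other positive root belongs to exactly one $M_\alpha$. Summing over $\alpha$, and using \eqref{sum} and Lemma \ref{comb}, we get
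$$
(\nu,H)\leq(\rho-D_\theta,H)\leq(h,H).
$$
Now $\nu\leq h$ by Lemma \ref{order}(ii).
\end{proof}

\begin{lemma}\label{sub}
Let $\Psi\subsetneq\Phi$ be such that $\Psi^\vee$ is a closed root subsystem of $\Phi^\vee$. Then $Z(\frac12\Psi)\subseteq Z'$.
\end{lemma}

\begin{proof}
Let $z$ be a vertex of $Z(\frac12\Psi)$. Then $2z$ is the neutral element for a regular nilpotent element $e$ of the subalgebra of the dual Lie algebra with roots $\Psi^\vee$. For $\gamma\notin\Psi$, both points $z\pm\gamma/2$ lie in $Z(\frac12\Phi)=\conv(W\rho)$, so $z\notin W\rho$. Thus $e$ is not regular in the dual Lie algebra, and it lies in the closure of the subregular orbit.

In the irreducible module of highest weight $\lambda$, the largest $k$ with $e^k\neq0$ is $\max_{w}\langle2z,w\lambda\rangle$. This number cannot increase on the closure of an orbit. So it is at most $\langle2h,\lambda\rangle$ for each dominant $\lambda$, which means that $z\in Z'$.
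\end{proof}

For a unitary character $\sigma$ of $T$ we have $R_\sigma=\frac12\Psi$, where $\Psi=\{\gamma;\ \sigma\circ\gamma^\vee=1\}$. If $\Psi\neq\Phi$, then $U_\sigma\subseteq Z'$ by Theorem \ref{B} and Lemma \ref{sub}. If $\Psi=\Phi$, then $\sigma$ extends to a unitary character of $G$, and $U_\sigma=U_{\mathbf 1}$. It remains to study this one set.

The image of $G$ in the adjoint group is normal of finite index, and the principal series $I_{P_0}(\chi_\nu)$ is a restriction from the adjoint group. So $U_{\mathbf 1}$ is the same for both groups, and we now assume that $G$ is adjoint. We use two known results.

\begin{enumerate}
\item[(H1)] The Aubert involution $\pi\mapsto\hat\pi$ preserves unitarizability of representations with Iwahori fixed vectors (\cite{BM1}, \cite{BM2}). For a Borel subgroup $B\supset T$, the modules $r_{\bar B}(\hat\pi)$ and $r_B(\pi)$ have the same subquotients (\cite{Au}).
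\item[(H2)] If $\nu\in U_{\mathbf 1}\setminus W\rho$, then $(\nu,\nu)\leq(h,h)$. This is the bound of \cite{BCT} for unitary modules other than the trivial and the Steinberg module, transferred to $G$ by \cite{BM1}, \cite{BM2}.
\end{enumerate}

\begin{proposition}\label{integral}
Let $S$ be a non-empty set of nodes of the Dynkin diagram, and $\nu=\rho-\sum_{j\in S}\omega_j$. If $\nu\in U_{\mathbf 1}$, then $\nu\leq h$.
\end{proposition}

\begin{proof}
Let $\pi$ be a unitarizable subquotient of $I_{P_0}(\chi_\nu)$, and put
$$
y=h-\nu=\sum_{j\in S}\omega_j-\xi .
$$
For regular $p\in\fa_0^*$, let $B_p\supset T$ be the Borel subgroup whose chamber contains $p$. Let $\mathcal C$ be the set of $p$ such that $\chi_\nu$ occurs in $r_{B_p}(\pi)$, or equivalently, such that $\pi\hookrightarrow I_{B_p}(\chi_\nu)$. It is a non-empty union of chambers.

Call a root $\gamma$, and its wall, \emph{critical} if $\langle\nu,\gamma^\vee\rangle=\pm1$. For a non-critical root, the rank one principal series is irreducible, so it does not depend on the Borel subgroup. Therefore $\mathcal C$ contains, together with $p$, each regular point which is not separated from $p$ by a critical wall. Call a node $j\notin S$ \emph{reachable} if $\omega_j$ or $-\omega_j$ lies in the closure of $\mathcal C$. We make two observations.

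\smallskip
(A) \emph{If neither $j$ nor any of its neighbors is in $S$, then $j$ is reachable.}

Indeed, a positive coroot other than $\alpha_j^\vee$ which involves $\alpha_j^\vee$ also involves a neighbor, so its value on $\nu$ is at least $2$. Thus $\pm\alpha_j$ are the only critical roots not orthogonal to $\omega_j$. Moving $p\in\mathcal C$ to infinity in the direction $\operatorname{sgn}(p,\alpha_j)\,\omega_j$, we cross no critical wall.

\smallskip
(B) \emph{Let $j$ be reachable. Assume that some component of the diagram without $j$ meets $S$ and contains a long root, or that $\Phi$ is of type $C_n$ and $j=n$. Then $(y,\omega_j)\geq0$.}

Let $Q=LV$ be the standard maximal parabolic subgroup attached to $j$. By (H1) we may replace $\pi$ by $\hat\pi$, and so assume that $B_p\subseteq\bar Q$ for some $p\in\mathcal C$. Then $r_{\bar Q}(\pi)$ has an irreducible subquotient $\tau$ with cuspidal support $(T,\chi_\nu)$, and $(e(\tau),\omega_j)=(\nu,\omega_j)$. On a component which meets $S$, the vector $\nu$ is singular. So $\tau$ is non-trivial on the corresponding simple factor of $L$, and hence on each root subgroup of that factor. Lemmas \ref{decay} and \ref{comb} give $(\nu,\omega_j)\leq(h,\omega_j)$.

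\smallskip
Suppose now that $y\not\geq0$. We derive a contradiction in each type.

\smallskip
\emph{Type $A_{n-1}$.} Since $\pi$ is Hermitian, $S$ is stable under $j\mapsto n-j$. Lemma \ref{order}(i) gives $(y,\omega_m)=(y,\omega_{n-m})<0$. We have $(\xi,\omega_m)=m/2$, and $(\omega_j+\omega_{n-j},\omega_m)=j$ for $j\leq m$. So $S$ contains neither $m$ nor $m-1$, and by symmetry it does not contain $m+1$. This contradicts (A) and (B) for $j=m$.

\smallskip
In all the other types Lemma \ref{order}(i) gives
\begin{equation}\label{neg}
(y,\omega_b)<0,\qquad\text{that is,}\qquad\sum_{j\in S}(\omega_j,\omega_b)<(\omega_b,\omega_b).
\end{equation}
In particular $b\notin S$.

\smallskip
\emph{Types $D$ and $E$.} Let the three arms at $b$ have $l_1-1$, $l_2-1$ and $l_3-1$ nodes. If $u$ is orthogonal to the simple roots of the $i$-th arm, then $(u,\omega_j)=(1-d/l_i)(u,\omega_b)$ for the node $j$ of that arm at distance $d$ from $b$. Take $u=\omega_b$. Since $1/l_1+1/l_2+1/l_3>1$, \eqref{neg} shows that some arm does not meet $S$. For a node $j$ on that arm, taking $u=y$ gives $(y,\omega_j)<0$. This contradicts (A) and (B).

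\smallskip
\emph{Type $C_n$, $n\geq2$.} Here \eqref{neg} says that $\sum_{j\in S}j<n$. If $n-1\notin S$, then (A) and (B) for $j=n$ contradict \eqref{neg}. Otherwise $S=\{n-1\}$ and $\nu=(n-1,\dots,2,1,1)$, which contradicts (H2).

\smallskip
\emph{Type $G_2$.} Here $\nu$ is a long root and $h$ is a short root, which contradicts (H2).

\smallskip
\emph{Type $F_4$.} We have $b=2$, and $(\omega_j,\omega_2)=3,6,4,2$ for $j=1,2,3,4$. So $S$ is one of $\{1\},\{3\},\{4\},\{1,4\}$. The values of $(\nu,\nu)$ are $25,21,29,17$, while $(h,h)=15$. This contradicts (H2).

\smallskip
\emph{Type $B_n$, $n\geq3$.} Here $b=n-1$. Let $s$ be the sum of the elements of $S\setminus\{n\}$. If $n\notin S$, then \eqref{neg} says that $s<n-1$. Hence $(y,\omega_n)=(s-n+1)/2<0$, which contradicts (A) and (B) for $j=n$. If $S=\{n\}$, then $(y,\omega_1)=-\frac12$, which contradicts (A) and (B) for $j=1$.

Finally, let $n\in S$ and $s>0$. By (B) and \eqref{neg}, it is enough to show that $n-1$ is reachable. Now \eqref{neg} gives $2s<n-1$. So $n-2\notin S$, and $\nu=(\dots,2,1,0)\in\Z^n$. The critical roots are $\pm e_{n-1}\pm e_n$ and some $e_k-e_l$ with $k,l<n$. If $\mathcal C$ contains a point $p'$ with $|p'_{n-1}|>|p'_n|$, then we can move it to infinity in the direction $\operatorname{sgn}(p'_{n-1})\,\omega_{n-1}$, and we are done.

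To find such a point, take a generic $p\in\mathcal C$ and consider $p-t(p_{n-1}\omega_{n-1}+p_ne_n)$ for $0\leq t<1$. This path crosses no critical wall. For $t$ close to $1$, the corresponding Borel subgroup lies in a parabolic subgroup with Levi factor $GL(1,F)^{n-2}\times SO(5,F)$. So $\pi$ embeds in a representation induced from an irreducible representation of this Levi factor, whose $SO(5,F)$-component has cuspidal support $(1,0)$. Recall that $SO(5)\cong PGSp(4)$. By \cite[\S3]{ST} there are exactly two such representations, namely those induced by $|\det|_F^{1/2}\mathrm{St}_{GL(2)}$ and by $|\det|_F^{1/2}\mathbf 1_{GL(2)}$. Their standard minimal Jacquet modules contain the exponents $(1,0)$ and $(-1,0)$, respectively. Thus each of them embeds in the principal series induced by $\chi_{(1,0)}$ from a Borel subgroup whose chamber satisfies $|p'_{n-1}|>|p'_n|$. Induction in stages gives the required point of $\mathcal C$.
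\end{proof}

\begin{proof}[Proof of Theorem \ref{C}]
By Theorem \ref{A}(ii), Proposition \ref{nonprincipal} and the discussion after Lemma \ref{sub}, it is enough to show that $U'=U_{\mathbf 1}\setminus W\rho$ lies in $Z'$. By (H2), $U'$ is compact. So we only have to consider an extreme point $\nu$ of $\conv(U')$. It belongs to $U'$, and we may assume that it is dominant. Put
$$
\Psi=\{\gamma\in\Phi;\ \langle\nu,\gamma^\vee\rangle\in\Z\}.
$$

We claim that $\nu\in Z(\frac12\Psi)$. If not, let $\lambda\neq0$ be the vector given by Lemma \ref{zono}(ii) for $R=\frac12\Psi$. For a root $\gamma$ with $(\lambda,\gamma)\neq0$, the number $\langle\nu,\gamma^\vee\rangle$ is either non-integral or of absolute value greater than $1$. Further, if $\epsilon w$ fixes $\nu$, then it preserves $\Psi$, and so it fixes $\lambda$. Thus the assumptions of Proposition \ref{deform} hold at $t=0$, and therefore for all small $|t|$. So $\nu\pm t\lambda\in U'$ for small $t$, which is impossible for an extreme point.

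If $\Psi\neq\Phi$, then $\nu\in Z'$ by Lemma \ref{sub}. Let $\Psi=\Phi$. We may assume that $\nu\neq0$, so that $(\nu,\omega_j)>0$ for each $j$. By Theorem \ref{B}(i), there is a root $\gamma$ with $(\gamma,\omega_j)>0$ and $\langle\nu,\gamma^\vee\rangle\leq1$. Then
$$
0\leq\langle\nu,\alpha_j^\vee\rangle\leq\langle\nu,\gamma^\vee\rangle\leq1 .
$$
Hence $\nu=\rho-\sum_{j\in S}\omega_j$ with $S\neq\emptyset$, and $\nu\in Z'$ by Proposition \ref{integral}.

Finally, the Kazhdan--Lusztig classification \cite{KL} attaches to the subregular orbit a tempered representation $\pi$ of the adjoint group with $\|\pi\|=h$. Its restriction gives such a representation for any isogenous group.
\end{proof}

\end{document}
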